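\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\divv}{div}

\title[Varieties with maximal abelian $p$-symmetry]{Classification of Calabi--Yau and rationally connected varieties\\ with maximal abelian $p$-symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Actions of finite abelian $p$-groups on Calabi--Yau manifolds and rationally connected varieties of arbitrary dimension are studied. A sharp bound is proved for actions on Calabi--Yau manifolds which do not preserve the volume form. Rationally connected varieties with maximal symmetry are shown to be towers of Fermat complete intersections, and their Calabi--Yau counterparts are shown to be coordinate divisors in such towers. It follows that in every dimension $n\geq130$ some finite abelian group acts faithfully on a rationally connected variety but on no rational one.
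\end{abstract}
\maketitle

\section{Introduction}
A \emph{Calabi--Yau manifold} is a simply connected complex projective manifold $X$ of dimension $n\geq2$ with trivial canonical bundle and $H^i(X,\OO_X)=0$ for $0<i<n$. The \emph{index} of a finite group action on $X$ is the order of the character by which the group acts on the holomorphic volume form.

For K3-surfaces, a sufficiently large action of index greater than one determines the geometry. Frantzen \cite{Fr} made this precise for groups containing a central antisymplectic involution with fixed points, by applying the equivariant minimal model program to the quotient. Building on the work of Nikulin \cite{Ni} and Mukai \cite{Mu}, Brandhorst and Hofmann \cite{BH} have since classified all finite group actions on K3-surfaces by lattice theory. Here we turn to arbitrary dimension, where neither lattice theory nor a classification of Fano varieties is available.

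Throughout, $p$ is a prime and
\[
G=\Z/q_1\times\dots\times\Z/q_r,\qquad q=q_0=\max_{i\geq1} q_i,\qquad c(G)=\sum_{i=1}^r\Big(1-\frac1{q_i}\Big),
\]
where the $q_i>1$ are powers of $p$. The number $c(G)$ is the \emph{complexity} introduced by Loginov \cite{Lo3}. Equivariant maps are understood up to an automorphism of the group.

\subsection*{Main results}
The following varieties appear in the classification.

\begin{definition}\label{fermat}
Let $n=c(G)$ be a positive integer and let $k\supset\C$ be a field. Let $\ell_0,\dots,\ell_r$ be linear forms defining distinct hyperplanes in $\PP^n_k$ such that $\big(\PP^n_k,\sum_{i=0}^r(1-1/q_i)\{\ell_i=0\}\big)$ is klt. The normalization of $\PP^n_k$ in the field generated by the radicals $(\ell_i/\ell_0)^{1/q_i}$ is a \emph{Fermat variety} for $G$. The reduced preimage of a hyperplane $\{\ell_i=0\}$ with $q_i=q$ is a \emph{Fermat divisor}.

\emph{Fermat towers} are defined inductively, starting from a point. Let $Z$ be a Fermat tower for $G_1$ and let $F$ be a Fermat variety for $G_2$ over $k=\C(Z)^{G_1}$. Then a $G_1\times G_2$-variety fibered over $Z$ with generic fiber $F\otimes_k\C(Z)$ is a Fermat tower. Its Fermat divisors are the closures of those of the generic fiber.
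\end{definition}

A Fermat variety is birational to a complete intersection of $r-n$ hypersurfaces $\sum_ia_iz_i^{q_i}=0$ in $\PP(q/q_0,\dots,q/q_r)$, given by the linear relations $\sum_ia_i\ell_i=0$. The boundary in the definition has degree $n+1-1/q$, so Fermat varieties are klt Fano varieties. Fermat towers are therefore rationally connected (\cite{Zh}, \cite{GHS}), and their quotients by the group are rational. We write
\[
F_G=\{z_0^{q_0}+z_1^{q_1}+\dots+z_r^{q_r}=0\}\subset\PP(q/q_0,\dots,q/q_r).
\]

\begin{theorem}\label{thmCY}
Let $G$ act faithfully and with index $m>1$ on a Calabi--Yau manifold $X$ of dimension $n$.
\begin{enumerate}
\item We have $c(G)\leq n+1/q$. If equality holds, then $m$ is one of the numbers $q_i$.
\item If $c(G)=n+1/q$ and $m=q$, then $X$ is equivariantly birational to a Fermat divisor in a Fermat tower for $G\times\Z/q$. If moreover $r=n+1$, then $X$ is equivariantly birational to $F_G$.
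\end{enumerate}
\end{theorem}

The bound is attained by $(\Z/q)^{jq-1}$ on a smooth intersection of $j$ diagonal hypersurfaces of degree $q$ in $\PP^{jq-1}$. Table \ref{tab} lists the hypersurface cases in dimensions two and three.

\begin{table}[h]
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|l|l}
$n$ & $G$ & $F_G$\\ \hline
2 & $(\Z/4)^3$ & $X_4\subset\PP^3$\\
2 & $\Z/8\times\Z/4\times\Z/2$ & $X_8\subset\PP(1,1,2,4)$\\ \hline
3 & $(\Z/5)^4$ & $X_5\subset\PP^4$\\
3 & $(\Z/9)^2\times(\Z/3)^2$ & $X_9\subset\PP(1,1,1,3,3)$\\
3 & $(\Z/8)^3\times\Z/2$ & $X_8\subset\PP(1,1,1,1,4)$\\
3 & $\Z/8\times(\Z/4)^3$ & $X_8\subset\PP(1,1,2,2,2)$\\
3 & $\Z/16\times\Z/8\times\Z/4\times\Z/2$ & $X_{16}\subset\PP(1,1,2,4,8)$
\end{tabular}
\vspace{2mm}
\caption{Groups with $r=n+1$ and $c(G)=n+1/q$}\label{tab}
\end{table}

\begin{corollary}\label{quintic}
Let $q=n+2$ be a prime power. If $(\Z/q)^{n+1}$ acts faithfully on a Calabi--Yau manifold $X$ of dimension $n$ and does not preserve the volume form, then $X$ is equivariantly isomorphic to the Fermat hypersurface of degree $q$ in $\PP^{n+1}$.
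\end{corollary}

In particular, the Fermat quintic is characterized among all Calabi--Yau threefolds by its diagonal symmetries. The second part of Theorem \ref{thmCY} rests on the following complete classification.

\begin{theorem}\label{thmRC}
Let $G$ act faithfully on a rationally connected complex variety $X$ of dimension $n$. Then $c(G)\leq n$, and equality holds if and only if $X$ is equivariantly birational to a Fermat tower. In the case of equality:
\begin{enumerate}
\item if $X$ is a terminal $G\Q$-factorial Fano variety of invariant Picard number one, then $X$ is a Fermat variety;
\item if $r=n+1$, then $X$ is equivariantly birational to $F_G$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thmCr}
For every $n\geq130$ there is a finite abelian $2$-group which acts faithfully on a rationally connected variety of dimension $n$ and does not embed into the Cremona group $\mathrm{Bir}(\PP^n_\C)$.
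\end{theorem}

\begin{remark}
Oguiso \cite{Og} characterized the Fermat quartic among K3-surfaces by finite symmetries. For $n=2$ the inequality of Theorem \ref{thmCY} can be read off from \cite{BH} (cf.\ \cite[Proposition 1.7]{LPZ}). Abelian groups acting on rational surfaces were determined by Beauville \cite{Be} in the elementary case and by Blanc \cite{Bl} in general.

The closest earlier work is due to Loginov. In \cite{Lo3} he proves $c(G)\leq n$ for all finite abelian groups acting on rationally connected varieties of dimension $n\leq3$, and asks whether this holds in every dimension. The three-dimensional cases of Theorem \ref{thmRC}(2) and of the conclusion of Theorem \ref{thmCr} are also his (\cite{Lo4}, \cite{Lo3}). His proofs use \cite{BH} and the classification of terminal threefold singularities. For elementary abelian groups the inequality $c(G)\leq n$ is the rank bound of Koll\'ar and Zhuang \cite[Corollary 11]{KZ}. For us this inequality is a preliminary step, and the substance of Theorem \ref{thmRC} is the case of equality.

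We do not treat groups whose order has several prime factors, nor actions of index one. We do not know whether equality can occur in Theorem \ref{thmCY} with $1<m<q$.
\end{remark}

\subsection*{Strategy}
We filter the representation ring of $G$ modulo $p$ and estimate the position of equivariant Euler characteristics in this filtration. The use of such Euler characteristics goes back to Haution \cite{Ha} and \cite{KZ}, and the computation in the group ring is in the spirit of Olson's work on zero-sum sequences \cite{Ol}.

On a Fano variety with $c(G)=n$ the estimate produces anticanonical divisors fixed by elements of order $q$. Their images span a linear system on $X/G$. Replacing them by general members yields another cover of $X/G$, with the same complexity and smaller exponent. Induction then shows that $X/G$ is a projective space, and the equivariant minimal model program leads to towers. Finally, a Calabi--Yau manifold is embedded into a uniruled variety with maximal symmetry by a variant of the inductive construction of Fermat varieties due to Shioda and Katsura \cite{SK}.

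\section{Equivariant Euler characteristics modulo $p$}\label{sec2}
In this section the ground field $k$ is any extension of $\C$. Varieties are geometrically integral. We use the terminology of \cite{KM}, as well as the Kawamata--Viehweg vanishing theorem for $\Q$-Cartier Weil divisors on klt pairs and Nadel's version of it for multiplier ideals.

A reduced $G$-stable closed subset $W$ is \emph{$G$-irreducible} if $G$ permutes its irreducible components transitively. Its \emph{inertia group} $I_W$ consists of the elements acting trivially on $W$. As $G$ is abelian, $G/I_W$ acts generically freely on $W$.

\subsection{Complexity and weights}
The first inequality of the next lemma is contained in \cite[Lemma 3.1]{Lo3}.

\begin{lemma}\label{subadd}
For a subgroup $H<G$ we have $c(G)\leq c(H)+c(G/H)$, and equality implies that $H$ is a direct factor. If $H\neq G$, then $c(H)<c(G)$.
\end{lemma}
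\begin{proof}
Let $G[p^j]$ denote the $p^j$-torsion subgroup. The formula
\[
c(G)=(p-1)^2\sum_{j\geq1}p^{-j-1}\log_p|G[p^j]|
\]
is additive in direct products and is immediate for cyclic groups. It gives the last claim. Moreover $|G[p^j]|\leq|H[p^j]|\cdot|(G/H)[p^j]|$. If equality holds for all $j$, every element of $G/H$ has a lift of the same order, and lifting a basis splits the extension.
\end{proof}

Let $\Lambda$ be the character group of $G$, with a basis $\psi_1,\dots,\psi_r$ of orders $q_1,\dots,q_r$. The representation ring modulo $p$ is
\[
R=\F_p[\Lambda]=\F_p[t_1,\dots,t_r]/(t_1^{q_1},\dots,t_r^{q_r}),\qquad t_i=\psi_i-1.
\]
We give $t_i$ the \emph{weight} $1/q_i$ and denote by $R^{\geq a}$ the span of the monomials of weight at least $a$. All weights lie in $\frac1q\Z$, and $R^{\geq1/q}$ is the augmentation ideal.

If $u$ is prime to $p$, then $\psi_i^{up^j}=(1+t_i^{p^j})^u$. Hence for a character $\psi$ of order $e>1$ the lowest weight part of $\psi-1$ is a nonzero linear combination of the monomials $t_i^{q_i/e}$, of weight $1/e$. In particular, the inclusion of the corresponding ring of a quotient of $G$ into $R$ respects the filtrations.

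The monomial $\prod t_i^{q_i-1}$ has weight $c(G)$. Multiplying by complementary monomials one finds:
\begin{equation}\label{dual}
\text{if $\xi\in R$ is annihilated by all monomials of weight $>d$, then $\xi\in R^{\geq c(G)-d}$.}
\end{equation}

\subsection{The basic estimate}
For a coherent $G$-sheaf $\mathcal F$ on a projective $k$-scheme we put $\chi_G(\mathcal F)=\sum(-1)^i[H^i(\mathcal F)]\in R$.

\begin{proposition}\label{estimate}
If $c(G/I_W)-\dim W\geq a$ for every $G$-irreducible subset $W$ of the support of $\mathcal F$, then $\chi_G(\mathcal F)\in R^{\geq a}$.
\end{proposition}
\begin{proof}
We use Noetherian induction on the support. By d\'evissage we may assume that $\mathcal F$ is a sheaf on a $G$-irreducible set $W$. After decomposing it under $I_W$ and twisting by characters, we may replace $G$ by $G/I_W$ and assume that the action is generically free. By Galois descent $\mathcal F$ is then generically isomorphic to a sum of copies of $\OO_W$. Generically isomorphic $G$-sheaves differ in the Grothendieck group by sheaves with smaller support. It therefore suffices to find an equivariant birational projective morphism $W'\to W$ with $\chi_G(\OO_{W'})\in R^{\geq c(G)-d}$, where $d=\dim W$.

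Let $Y\to W/G$ be a resolution and let $W'$ be the normalization of $Y$ in the total ring of fractions of $W$. This ring is generated over $k(Y)$ by semi-invariant units $z_i$ with characters $\psi_i$. Write $\divv(z_i^{q_i})=\sum_jv_{ij}D_j$ on $Y$, and for $\alpha\in\Z^r$ put $\lambda_j(\alpha)=\sum_i\alpha_iv_{ij}\,q/q_i$. The eigensheaf of $\OO_{W'}$ with character $\psi^\alpha$ is $\OO_Y(\sum_j\lfloor\lambda_j(\alpha)/q\rfloor D_j)\,z^\alpha$. Let $\varphi(\alpha)\in\F_p$ be its Euler characteristic, so that
\[
\xi:=\chi_G(\OO_{W'})=\sum_{\alpha\in\prod\Z/q_i}\varphi(\alpha)\psi^\alpha .
\]

The function $\chi(Y,\OO_Y(\sum b_jD_j))$ is an integer-valued polynomial of degree at most $d$ in the $b_j$. It is thus an integral combination of the products $\prod_j\binom{b_j}{\beta_j}$ with $\sum\beta_j\leq d$. In $\F_p[[T]]$ we have $(1+T)^q=1+T^q$, so for every $\lambda\in\Z$ the coefficient of $T^{q\beta}$ in $(1+T)^\lambda$ is $\binom{\lfloor\lambda/q\rfloor}{\beta}$. Consequently
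\[
\varphi(\alpha)=\Phi\Big(\prod_j(1+T_j)^{\lambda_j(\alpha)}\Big)
\]
for a linear form $\Phi$ which vanishes on all power series of order greater than $qd$.

Taking the difference $\varphi(\alpha+e_i)-\varphi(\alpha)$ multiplies the argument of $\Phi$ by $\prod_j(1+T_j^{q/q_i})^{v_{ij}}-1$, a series of order at least $q/q_i$. The same operation multiplies $\xi$ by $\psi_i^{-1}-1=-\psi_i^{-1}t_i$. Hence $\xi$ is annihilated by all monomials of weight greater than $d$, and \eqref{dual} applies.
\end{proof}

If $G$ acts faithfully on a variety of dimension $n$ and $W$ has codimension $d$, Lemma \ref{subadd} gives
\begin{equation}\label{stratum}
c(G/I_W)-\dim W\geq\big(c(G)-n\big)+\big(d-c(I_W)\big).
\end{equation}

\begin{corollary}\label{bound}
Let $G$ act faithfully on a projective variety $X$ of dimension $n$ with rational singularities. Then $\chi_G(\OO_X)\in R^{\geq c(G)-n}$. If $\chi(\OO_X)$ is prime to $p$, then $c(G)\leq n$.
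\end{corollary}
\begin{proof}
We may replace $X$ by an equivariant resolution. Then $I_W$ acts faithfully on the normal space of $W$ at a generic point, so it has rank at most $d$ and $c(I_W)\leq d$. The claim follows from \eqref{stratum} and Proposition \ref{estimate}.
\end{proof}

\subsection{Inertia groups on singular varieties}
For a prime divisor $E$ over $X$ we denote by $v_E$ its valuation and by $a(E)$ its log discrepancy. Our induction requires a condition slightly weaker than terminality.

\begin{definition}
A klt variety $X$ with a faithful $G$-action is \emph{almost terminal} if for every exceptional prime divisor $E$ over $X$ there is a $G$-invariant $\Q$-Cartier Weil divisor $A$ with $0<v_E(A)<a(E)$.
\end{definition}

By Kummer theory $v_E$ takes the value $1$ on some semi-invariant rational function. Terminal varieties are therefore almost terminal.

\begin{lemma}\label{inertia}
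Let $G$ act faithfully on a klt pair $(X,B)$ and let $W\subset X$ be $G$-irreducible of codimension $d\geq1$. Then $c(I_W)\leq d-1/q$. If $B=0$, $X$ is almost terminal and $d\geq2$, then $c(I_W)\leq d-2/q$.
\end{lemma}
\begin{proof}
For $d=1$ the group $I=I_W$ is cyclic, so let $d\geq2$. Choose invariant functions which restrict to a transcendence basis of $k(W/G)$, and pass to the geometric generic fiber of the map they define. We obtain a klt germ $x\in X$ of dimension $d$ over an algebraically closed field, with a faithful action of $I$. A prime divisor over this germ restricts to one over the original variety, with the same log discrepancy and the same values on divisors.

By \cite[Lemma 1]{Xu} every klt germ has a plt blow-up, and by \cite[\S2]{LX} plt blow-ups pull back to plt blow-ups under finite crepant morphisms of germs. Applying this to the quotient by $I$, we find an $I$-equivariant projective birational morphism $f:\tilde X\to X$ whose exceptional set is a prime divisor $E=f^{-1}(x)$, such that $-E$ is $f$-ample and $(\tilde X,\tilde B+E)$ is plt. By adjunction $E$ carries an $I$-invariant klt log Fano structure. In particular, it has rational singularities and $\chi(\OO_E)=1$. The kernel $I_0$ of the action on $E$ is cyclic, and Corollary \ref{bound} yields
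\[
c(I)\leq c(I_0)+c(I/I_0)\leq(1-1/q)+(d-1).
\]

Now assume that $B=0$, that $X$ is almost terminal, and that equality holds. Then $c(I/I_0)=\dim E$. Choose an invariant divisor $A$ with $0<\gamma=v_E(A)<a(E)$ and consider the Weil divisor $\tilde A=-f^*A+\gamma E$. For small $\varepsilon>0$ the divisor
\[
\tilde A-\big(K_{\tilde X}+(1-\varepsilon)E\big)\equiv_f\big(\gamma-a(E)+\varepsilon\big)E
\]
is $f$-ample, and the same holds for $\tilde A-E$ in place of $\tilde A$. So $\OO(\tilde A)$ and $\OO(\tilde A-E)$ have no higher direct images. Their direct images agree, because $\divv\phi\geq A$ near $x$ implies $v_E(\phi)>0$. Hence $\mathcal Q=\OO(\tilde A)/\OO(\tilde A-E)$ has no cohomology.

On the other hand, $\mathcal Q$ is a torsion-free sheaf of rank one on $E$. After a twist by a character it is an $I/I_0$-sheaf generically isomorphic to $\OO_E$. By the first part of the lemma applied to $E$, together with \eqref{stratum} and Proposition \ref{estimate}, every $I/I_0$-sheaf supported on a proper subset of $E$ has Euler characteristic divisible by $p$. Thus $\chi(\mathcal Q)\equiv1\pmod p$, a contradiction. Since $c(I)\in\frac1q\Z$, the lemma follows.
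\end{proof}

\section{Rationally connected varieties with maximal symmetry}\label{sec3}
The main step towards Theorem \ref{thmRC} is the following proposition. It will be applied to generic fibers, so $k\supset\C$ remains arbitrary.

\begin{proposition}\label{fano}
Let $X$ be an almost terminal Fano $G$-variety over $k$ of dimension $n=c(G)$. Assume that $Y=X/G$ is $\Q$-factorial of Picard number one. Then $X$ is a Fermat variety.
\end{proposition}

Let $\pi:X\to Y$ be the quotient map. For a prime divisor $D\subset Y$ let $e_D$ be the ramification index and $\tilde D=\pi^*D/e_D$ the reduced preimage. Put
\[
\Delta=\sum(1-1/e_D)D,\qquad L=-(K_Y+\Delta).
\]
Then $\pi^*L=-K_X$, and $(Y,\Delta)$ is klt. An \emph{orbifold divisor} for $\Delta$ is an integral combination of the $\Q$-divisors $D/e_D$. Pull-back identifies orbifold divisors with the $G$-invariant Weil divisors on $X$.

Let $\Gamma$ be the group of orbifold divisors modulo principal divisors of $Y$. We normalize the degree on $\Gamma$ by $\deg L=1$. The divisor of a semi-invariant rational function with character $\psi$ defines a class $B_\psi\in\Gamma$. This embeds $\Lambda$ into $\Gamma$.

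\subsection{The anticanonical system}
Let $s$ be the number of indices $i\geq1$ with $q_i=q$.

\begin{lemma}\label{mirrors}
We have $\Gamma=\Z L\oplus\Lambda$. There are exactly $s+1$ prime divisors $D_0,\dots,D_s$ with ramification index $q$. Each class $D_j/q$ lies in $L+\Lambda$, and each pair $(X,\tilde D_j)$ is log canonical.
\end{lemma}
\begin{proof}
By Proposition \ref{estimate}, Lemma \ref{inertia} and \eqref{stratum}, the Euler characteristic of a $G$-sheaf supported in codimension one lies in $R^{\geq1/q}$. It lies in $R^{\geq2/q}$ unless the support contains a divisor $\tilde D$ with $e_D=q$. The space $\bar\Lambda=R^{\geq1/q}/R^{\geq2/q}$ has dimension $s$, and $\psi\mapsto\bar\psi=\psi-1$ identifies it with $\Lambda/\Lambda[q/p]$.

For an orbifold divisor $B$ write $\chi(B)=\chi_G(\OO_X(\pi^*B))$. We have $\chi(0)=1$. Up to a character, the sheaf $\OO(\pi^*B)/\OO(\pi^*B-\tilde D)$ is generically isomorphic to $\OO_{\tilde D}$. Therefore
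\begin{equation}\label{theta}
\chi(B)\equiv1+\theta(B)\mod R^{\geq2/q},
\end{equation}
where $\theta:\Gamma\to\bar\Lambda$ is the homomorphism sending $D/e_D$ to $\chi_G(\OO_{\tilde D})$. Let $D_0,\dots,D_N$ be the prime divisors with ramification index $q$ and put $\theta_j=\theta(D_j/q)$. On all other generators $D/e_D$ the map $\theta$ vanishes.

Since $\chi(B_\psi)=\psi^{-1}$, we have $\theta(B_\psi)=-\bar\psi$. So the $\theta_j$ span $\bar\Lambda$. By Serre duality $\chi(-L)=\chi_G(\omega_X)=(-1)^n$, whence $\theta(L)=0$. The coefficient of $D_j$ in $L$ is $1/q$ modulo $\Z$, and this equation reads
\begin{equation}\label{sum}
\theta_0+\dots+\theta_N=0 .
\end{equation}
In particular $N\geq s$.

If $\deg B>-1$, then $\OO_X(\pi^*B)$ has no higher cohomology. By \eqref{theta} it has a nonzero section, hence a semi-invariant one. So some class in $B+\Lambda$ is effective. For $-1<\deg B\leq0$ this forces $B\in\Lambda$, and we obtain $\Gamma=\Z L\oplus\Lambda$.

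Recording the coefficients of the $D_j/q$ modulo $q$ defines a surjection $\Gamma\to(\Z/q)^{N+1}$. Its reduction modulo $p$ kills $\Lambda[q/p]$ and induces a surjection $\F_pL\oplus\bar\Lambda\to\F_p^{N+1}$. Hence $N=s$, this map is bijective, and \eqref{sum} is the only relation among the $\theta_j$ up to scalars. By bijectivity, an effective orbifold divisor with class in $L+\Lambda$ contains some $D_j/q$. All degrees are integers, so it equals $D_j/q$.

It follows that a basis of semi-invariants of $H^0(X,\pi^*L)$ is indexed by a subset $S\subset\{0,\dots,s\}$, where the $j$-th element has divisor $\tilde D_j$. Its character $\rho_j$ satisfies $\theta_j=\theta(L+B_{\rho_j})=-\bar\rho_j$. Therefore
\[
1\equiv\chi(L)=\sum_{j\in S}\rho_j\equiv|S|-\sum_{j\in S}\theta_j\mod R^{\geq2/q}.
\]
Thus $S$ is nonempty and $\sum_{j\in S}\theta_j=0$. This is only possible for $S=\{0,\dots,s\}$.

Finally, let $\mathcal J$ be the multiplier ideal of $(X,(1-\varepsilon)\tilde D_j)$ for $0<\varepsilon<1$. It has no higher cohomology by Nadel vanishing, and $\chi(\mathcal J)\equiv\chi(\OO_X)=1\pmod p$. Hence $H^0(\mathcal J)\neq0$ and $\mathcal J=\OO_X$.
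\end{proof}

The divisors $D_j$ are thus linearly equivalent and of degree $q$. The classes $(D_j-D_0)/q$ generate a subgroup $\Lambda_0\cong(\Z/q)^s$, and
\[
\Lambda=\Lambda_0\oplus\Lambda_1,
\]
where $\Lambda_1$ consists of the classes with integral coefficients along $D_1,\dots,D_s$. The exponent of $\Lambda_1$ is smaller than $q$.

\subsection{The groups $(\Z/q)^r$}

\begin{lemma}\label{homocyclic}
If $s=r$, then $Y\cong\PP^n_k$.
\end{lemma}
\begin{proof}
Since $\Lambda=\Lambda_0$, the inertia groups of the $\tilde D_j$ generate $G$. By Lemma \ref{inertia} no subset of $X$ has inertia group $G$, so the $D_j$ have no common point. Hence $H=D_0$ is an ample and base point free Cartier divisor. Moreover
\[
\deg(-K_Y)=\deg(L+\Delta)\geq1+(r+1)(q-1)=(n+1)\deg H .
\]
We conclude with the argument of Kobayashi and Ochiai. As $Y$ is klt, $\OO_Y(jH)$ has no higher cohomology for $j\geq-n$. The polynomial $\chi(Y,jH)$ therefore vanishes at $j=-1,\dots,-n$ and equals $1$ at $j=0$, so it is $\binom{j+n}{n}$. This gives $H^n=1$ and $h^0(H)=n+1$. The morphism $Y\to\PP^n_k$ defined by $|H|$ is finite and birational, hence an isomorphism.
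\end{proof}

\subsection{Lowering the exponent}

\begin{lemma}\label{lower}
If $s<r$, then there are an abelian $p$-group $G'$ of exponent $q/p$ with $c(G')=n$ and an almost terminal Fano $G'$-variety $X'$ with $X'/G'=Y$.
\end{lemma}
\begin{proof}
\emph{Construction.} We have $q\geq p^2$. Since $\sum_{i\geq1}1/q_i=r-n$ is an integer, $p$ divides $s$. Let $e_1,\dots,e_l$ consist of $s/p$ copies of $q/p$ followed by $s$ copies of $p$, and put $e_0=q/p$. Then
\begin{equation}\label{same}
\sum_{i=1}^l(1-1/e_i)=s(1-1/q).
\end{equation}

Fix a log resolution $\tilde Y$ of $(Y,\Delta)$ on which the moving part of the linear system spanned by $D_0,\dots,D_s$ is free. Choose general members $H_0,\dots,H_l$ of this system. They are reduced and have no components in common with each other or with $\Delta$. Write $\Delta=\Delta''+(1-1/q)\sum D_j$ and set
\[
\Delta'=\Delta''+\sum_{i=0}^l(1-1/e_i)H_i .
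\]
By \eqref{same}, $-(K_Y+\Delta')\equiv L+\frac{p-1}{q}D_0$ is ample.

If $B$ represents a class in $\Lambda_1$ and has coefficient $b$ along $D_0$, then $B+b(H_0-D_0)$ is an orbifold divisor for $\Delta'$. This rule and the classes $(H_i-H_0)/e_i$ define a homomorphism from $\Lambda'=\Lambda_1\oplus\bigoplus_{i=1}^l\Z/e_i$ to the class group of orbifold divisors for $\Delta'$. Inspecting the coefficients along $H_1,\dots,H_l$ and then along $H_0$ shows that it is injective.

For each element of a basis of $\Lambda'$, of order $e$ and represented by $B$, write $eB=\divv g$ and adjoin $g^{1/e}$ to $k(Y)$. Let $X'$ be the normalization of $Y$ in this extension. By injectivity $X'$ is geometrically integral, and its Galois group $G'$ is dual to $\Lambda'$. Thus $G'$ has exponent $q/p$, and $c(G')=n$ by \eqref{same}.

The ramification index along a prime divisor is the order of the group of coefficients of $\Lambda'$ along it, taken modulo $\Z$. Along $\Delta''$ these coefficients are those of $\Lambda$, because $\Lambda_0$ contributes nothing there. So the branch divisor of $X'$ is $\Delta'$.

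\emph{Discrepancies.} Let $v$ be the valuation of a prime divisor over $Y$, and let $a(v)$ and $a'(v)$ be its log discrepancies for $\Delta$ and $\Delta'$. Put
\[
\mu=\min_jv(D_j),\qquad\delta_j=v(D_j)-\mu,\qquad\eta_i=v(H_i)-\mu .
\]
The $\delta_j$ and $\eta_i$ are nonnegative integers. Since $(X,\tilde D_j)$ is log canonical,
\begin{equation}\label{lc}
a(v)\geq(\mu+\delta_j)/q\quad\text{for all }j.
\end{equation}
If all $\eta_i$ vanish, then
\begin{equation}\label{etazero}
a'(v)=a(v)+\frac{p-1}{q}\,\mu+\Big(1-\frac1q\Big)\sum_j\delta_j ,
\end{equation}
which is positive and at least $p\mu/q$.

This applies to the exceptional divisors of $\tilde Y\to Y$ and to the strict transforms of the components of $\Delta$. Let $E$ run through all of these. Together with the strict transforms $\tilde H_i$ they form a simple normal crossing divisor. Let $a_0(v)\geq0$ be the log discrepancy of $v$ for this reduced divisor. For every $v$ we have $\eta_i=v(\tilde H_i)$ and $\mu(v)=\sum_E\mu(E)v(E)$, so that
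\begin{equation}\label{snc}
a'(v)=a_0(v)+\sum_Ea'(E)v(E)+\sum_i\frac{\eta_i}{e_i}\ \geq\ \frac{p\mu}{q}+\sum_i\frac{\eta_i}{e_i}.
\end{equation}
In particular $(Y,\Delta')$ is klt, and $X'$ is a klt Fano variety.

\emph{Almost terminality.} In a cover, log discrepancies and values on divisors are both multiplied by the ramification index. Let $v$ be exceptional over $Y$. By assumption there is an orbifold divisor $B=B''+\sum b_jD_j/q$ with $0<v(B)<a(v)$, where $b_j\in\Z$ and $B''$ is an orbifold divisor for $\Delta''$. We need an orbifold divisor $B'$ for $\Delta'$ with $0<v(B')<a'(v)$. There are four cases.
\begin{itemize}
\item Let $\eta\neq0$ and $\mu>0$. Recall that $e_0=e_1=q/p$. Take $B'=H_i/e_i$, where $i\in\{0,1\}$ is an index with the smaller value of $\eta_i$. Then $0<v(B')<a'(v)$ by \eqref{snc}.

\item Let $\eta\neq0$ and $\mu=0$. Take $B'=H_i/e_i$ with $\eta_i>0$. By \eqref{snc} we have $v(B')\leq a'(v)$. Equality would mean that $a_0(v)=0$ and that the center of $v$ lies on no component of the normal crossing divisor outside $\tilde H_i$. Then $v$ would be a component of $\tilde H_i$, which is not exceptional.

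\item Let $\eta=0$ and $\mu>0$. By \eqref{lc} and \eqref{etazero} we may take $B'=H_0/e_0$, unless $\delta=0$ and $a(v)=\mu/q$. In that case $B'=pB''+(\sum b_j)H_0/e_0$ satisfies $0<v(B')=p\,v(B)<p\,a(v)=a'(v)$.

\item Let $\eta=0$ and $\mu=0$. If $\delta=0$, take $B'=B''$. Otherwise $a(v)\geq1/q$ and $a'(v)\geq a(v)+1-1/q\geq1$. A principal divisor with $v(B')=1$ works unless $a(v)=1/q$. In that case $v(B)\notin\frac1q\Z$, so $v(B'')\notin\Z$. Adding a principal divisor to $B''$ we achieve $0<v(B')<1$.\qedhere
\end{itemize}
\end{proof}

\subsection{The branch divisor}

\begin{proof}[Proof of Proposition \ref{fano}]
Lemmas \ref{homocyclic} and \ref{lower} show, by induction on the exponent, that $Y\cong\PP^n_k$. From now on degrees are the usual ones, so $\deg\Delta<n+1$.

Let $H$ be a hyperplane. The group $M=\Gamma/\Z H=\bigoplus_D\Z/e_D$ contains $\Lambda$. It has $s+1$ cyclic factors of order $q$, so the inclusion is strict and
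\[
\sum_D(1-1/e_D)=c(M)>n .
\]
If the $D_j$ had degree at least two, then $\deg\Delta\geq c(M)+(s+1)(1-1/q)>n+1$. Hence $D_0\sim H$.

Now $\Gamma=\Z(D_0/q)\oplus\Lambda$ gives $M\cong\Z/q\oplus\Lambda$. So $\Delta$ has $r+1$ components, with ramification indices $q_0,\dots,q_r$, and $c(M)=n+1-1/q$. A component of degree at least two would give $\deg\Delta\geq c(M)+1/2\geq n+1$. Thus the components are hyperplanes $\{\ell_i=0\}$.

The classes $\frac1{q_i}\divv(\ell_i/\ell_0)$ generate a subgroup of $\Gamma$ of order $|G|$, which must be $\Lambda$. After rescaling the $\ell_i$ by elements of $k^*$, the field $k(X)$ is therefore generated by the radicals $(\ell_i/\ell_0)^{1/q_i}$.
\end{proof}

\subsection{Fermat towers}
We return to complex varieties. The equivariant minimal model program (\cite{BCHM}, \cite{Pr}) transforms a uniruled projective $G$-manifold into a \emph{$G$-Mori fiber space} $X'\to Z$. Here $X'$ is terminal, all its invariant Weil divisors are $\Q$-Cartier, $\dim Z<\dim X'$, the divisor $-K_{X'}$ is relatively ample, and the invariant relative Picard number is one.

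\begin{proposition}\label{mori}
Let $G$ act faithfully on a uniruled projective manifold $X$ of dimension $c(G)$ with $H^i(X,\OO_X)=0$ for $i>0$. Let $X'\to Z$ be a $G$-Mori fiber space obtained from $X$, and let $G_2$ be the kernel of the action on $Z$. Then $G=G_1\times G_2$ with $c(G_1)=\dim Z$. The generic fiber is $F\otimes_k\C(Z)$ for a Fermat variety $F$ for $G_2$ over $k=\C(Z)^{G_1}$.
\end{proposition}
\begin{proof}
A resolution of $Z$ has no holomorphic forms of positive degree, because $X$ has none. Corollary \ref{bound} gives $c(G/G_2)\leq\dim Z$. Applied to the generic fiber, it gives $c(G_2)\leq\dim X-\dim Z$. By Lemma \ref{subadd} both inequalities are equalities and $G_2$ has a complement $G_1$.

Let $F$ be the generic fiber of $X'/G_1\to Z/G_1$. By Galois descent $F\otimes_k\C(Z)$ is the generic fiber of $X'\to Z$, so $F$ is a terminal Fano variety. Every divisor on $F/G_2$ comes from a $G$-invariant divisor on $X'$. Hence $F/G_2$ is $\Q$-factorial of Picard number one, and Proposition \ref{fano} applies.
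\end{proof}

\begin{proof}[Proof of Theorem \ref{thmRC}]
Statement (1) is a special case of Proposition \ref{fano}. For the other claims we may assume that $X$ is smooth and projective. The inequality is Corollary \ref{bound}, and a Fermat tower for $G$ has dimension $c(G)$ by definition. Conversely, if $c(G)=n$, we apply Proposition \ref{mori}. The base $Z$ is rationally connected, so it is birational to a Fermat tower by induction on the dimension.

Let $r=n+1$, that is, $\sum_{i\geq1}1/q_i=1$. Each stage of a tower contributes a positive integer to this sum, so $X$ is birational to a Fermat variety over $\C$. Any $n+1$ of its $n+2$ hyperplanes have total coefficient at least $n$. As the pair is klt, they have no common point. Hence all coefficients of the unique linear relation among the $\ell_i$ are nonzero. After rescaling, the relation is $\sum\ell_i=0$, and the variety is birational to $F_G$.
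\end{proof}

\section{Calabi--Yau manifolds with maximal symmetry}\label{sec4}
In this section $G$ acts faithfully on a Calabi--Yau manifold $X$ of dimension $n$. Its character $\kappa$ on the volume form has order $m>1$.

\subsection{The bound}

\begin{proposition}\label{cybound}
We have $c(G)\leq n+1/q$. If equality holds, there is a divisor in $X$ whose inertia group is a cyclic direct factor of $G$ of order $m$.
\end{proposition}
\begin{proof}
We may assume $w=c(G)-n>0$. By Corollary \ref{bound} the element $\xi=\chi_G(\OO_X)=1+(-1)^n\kappa^{-1}$ lies in the augmentation ideal, so $\xi=1-\kappa^{-1}$ in $R$. Its lowest weight part is a nonzero linear combination of the $t_i^{q_i/m}$.

Choose $j\geq1$ with $q_j=q$. Multiplication by $t_j$ kills this part only if it is a multiple of $t_j^{q-1}$. This forces $q=m=2$, and then we replace $j$ by any other index. Thus we may assume that $t_j\xi$ has a nonzero term of weight $1/q+1/m$.

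Let $W$ be $G$-irreducible of codimension $d\geq1$. The group $I_W$ acts faithfully on the normal space at a general point of $W$, and the order of the determinant divides $m$. Hence $I_W$ embeds into
\[
\{(\zeta_1,\dots,\zeta_d)\in\mu_q^d:(\zeta_1\cdots\zeta_d)^m=1\}\cong\Z/m\times(\Z/q)^{d-1}.
\]
By \eqref{stratum},
\begin{equation}\label{cystratum}
c(G/I_W)-\dim W\geq w+\frac1m+\frac{d-1}{q}.
\end{equation}

Let $z$ be a semi-invariant rational function with character $\psi_j$. The $G$-subsheaves $z\OO_X$ and $\OO_X$ of $\C(X)$ agree generically. So Proposition \ref{estimate} gives
\[
t_j\xi=\chi_G(z\OO_X)-\chi_G(\OO_X)\in R^{\geq w+1/m},
\]
and hence $w\leq1/q$. If $w=1/q$, then equality must hold in \eqref{cystratum} for some divisor $W$. This means $|I_W|=m$ and $c(G)=c(I_W)+c(G/I_W)$. By Lemma \ref{subadd}, $I_W$ is a direct factor.
\end{proof}

This proves the first part of Theorem \ref{thmCY}.

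\subsection{A uniruled variety containing $X$}
Assume now that $c(G)=n+1/q$ and $m=q$. By Proposition \ref{cybound} a cyclic subgroup $I<G$ of order $q$ fixes a smooth prime divisor $D\subset X$ pointwise. We identify $I$ with $\mu_q$ by its action on a local equation of $D$. Let $\mu_q$ also act on the Fermat curve
\[
C=\{x^q+y^q+z^q=0\}\subset\PP^2
\]
by multiplying $z$, and put $X^+=(X\times C)/\mu_q$. The group $G^+=G\times\Z/q$ acts faithfully on $X^+$, the second factor by multiplying $x$. We have
\[
c(G^+)=n+1=\dim X^+ .
\]
The points of $C$ with $x=0$ form a free $\mu_q$-orbit. So the image $X_0$ of $X\times\{x=0\}$ is a divisor in the smooth locus of $X^+$. It is $G$-isomorphic to $X$ and has inertia group $\Z/q$.

\begin{lemma}\label{plus}
The variety $X^+$ is uniruled, and $H^i(X^+,\OO)=0$ for $i>0$.
\end{lemma}
\begin{proof}
The group $\mu_q$ acts with weight $1$ on the volume form of $X$, and with weights in $\{1,\dots,q-2\}$ on the holomorphic $1$-forms of $C$. The weights on holomorphic forms of positive degree on $X\times C$ thus lie in $\{1,\dots,q-1\}$. None of these forms is invariant, which gives the vanishing.

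Let $T$ be the blow-up of $X\times C$ along $D\times\{z=0\}$, with exceptional divisor $E$. The group $\mu_q$ acts by scalars on the normal bundle of the center, so it fixes $E$ pointwise. The canonical divisor of $T/\mu_q$ therefore pulls back to
\[
N=K_T-(q-1)E=\mathrm{pr}_C^*K_C-(q-2)E .
\]

Let $B\subset X$ be a general complete intersection curve. It meets $D$ transversally in $d>0$ points. On the strict transform $S\subset T$ of $B\times C$, let $\Phi$ be the class of a fiber over $C$. For $b\in B\cap D$ let $C_b$ be the strict transform of $\{b\}\times C$. These curves are disjoint and $C_b^2=-q$. So the divisor $P=q\Phi+\sum C_b$ satisfies $P\cdot C_b=0$ and is nef.

We have $N\cdot\Phi=0$ and $N\cdot C_b=q(q-3)-q(q-2)=-q$. Hence $N\cdot P=-dq<0$. The surfaces $S$ form a covering family, so $N$ is not pseudoeffective. The same then holds for the canonical divisor of a resolution of $X^+$, which is uniruled by \cite{BDPP}.
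\end{proof}

\subsection{Classification}
We use a theorem of Koll\'ar and Larsen \cite[Theorem 14]{KL}: if a simply connected projective manifold with trivial canonical bundle is not a product, then every variety of smaller dimension which it dominates rationally is rationally connected. It applies to $X$, since $X$ has no holomorphic forms of intermediate degree.

\begin{proof}[Proof of Theorem \ref{thmCY}(2)]
The variety $X^+$ has quotient singularities. By Lemma \ref{plus} we may apply Proposition \ref{mori} to an equivariant resolution. We obtain a $G^+$-Mori fiber space $X'\to Z$ whose generic fiber comes from a Fermat variety $F$.

Divisors contracted by the minimal model program are uniruled, and so are divisors of $X'$ which do not dominate $Z$. Since $X_0\cong X$ is not uniruled, its transform is a divisor on $X'$ dominating $Z$. Its inertia group has order $q$ and acts trivially on $Z$. It is therefore the closure of a Fermat divisor of the generic fiber.

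We claim that $Z$ is rationally connected. If $\dim Z<n$, this is the theorem of Koll\'ar and Larsen. If $\dim Z=n$, then $F$ is a curve with group $(\Z/2)^2$, so $q=2$ and $C\cong\PP^1$. The quotient $X/I$ is uniruled, because $X\to X/I$ is ramified along a divisor. The base of its maximal rationally connected fibration has dimension less than $n$ and is dominated by $X$. This base is thus rationally connected, and so is $X/I$ by \cite{GHS}. The map $X^+\to X/I$ has general fiber $C$. Hence $X^+$ and $Z$ are rationally connected as well.

By Theorem \ref{thmRC} the variety $Z$ is birational to a Fermat tower, and the first claim follows. If $r=n+1$, then $G^+$ has rank $\dim X^++1$. As in the proof of Theorem \ref{thmRC}, the tower has a single stage and is birational to $F_{G^+}$. Its Fermat divisors are obtained by setting a variable of exponent $q$ equal to zero, which gives $F_G$.
\end{proof}

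\begin{proof}[Proof of Corollary \ref{quintic}]
We have $c(G)=(n+1)(1-1/q)=n+1/q$. So $m=q$, and $X$ is equivariantly birational to the smooth hypersurface $F_G$. A birational map between projective manifolds with trivial canonical bundle is an isomorphism in codimension one. It is an isomorphism if $n=2$. It is also one if $n\geq3$, since then $F_G$ has Picard number one.
\end{proof}

\section{Cremona groups}\label{sec5}
A finite subgroup of $\mathrm{Bir}(\PP^n_\C)$ acts faithfully on a rational projective manifold. By Theorem \ref{thmRC}(2), in order to prove Theorem \ref{thmCr} it suffices to find a $2$-group $G$ with $r=n+1$ and $c(G)=n$ for which $F_G$ is not rational.

Let $q$ be the power of two with $q/2<n+1\leq q$. If $q=2n$, take $G=\Z/2\times(\Z/q)^n$. Then $F_G$ is a smooth double cover of $\PP^n$ branched in degree $2n$, which is not rational by \cite{Pu1}. Otherwise put $a=2n+2-q\geq4$ and $b=q-n-1$, and take
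\[
G=(\Z/q)^a\times\big(\Z/\tfrac q2\big)^b,\qquad X=F_G\subset\PP(1^{a+1},2^b).
\]
Here $a+b=n+1$ and $a+2b=q$, so $c(G)=n$. The following proof adapts Zhuang's argument for smooth complete intersections \cite{Zhu} to this weighted hypersurface.

\begin{proposition}
For $n\geq130$ the variety $X$ is not rational.
\end{proposition}
\begin{proof}
The hypersurface $X$ is quasi-smooth and well formed. Its class group is generated by $-K_X=\OO(1)$, and $\OO(2)$ is a very ample line bundle. Singularities occur only for $b\geq2$ and are locally of the form $(\C^{a+1}/\pm1)\times\C^{b-2}$. As $a\geq4$, every exceptional divisor over $X$ has log discrepancy at least two.

Assume that $X$ is rational. By the Noether--Fano inequality there is a mobile linear system $\mathcal M\subset|\OO(\nu)|$ such that $(X,\frac1\nu\mathcal M)$ is not canonical. Let $N\sim_\Q\OO(1)$ be $1/\nu$ times the average of many general members of $\mathcal M$.

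On a smooth hypersurface of dimension $n$, a mobile subsystem of $|\OO(\nu)|$ taken with coefficient $2/\nu$ is log canonical outside a set of dimension at most one. This follows from the multiplicity bound of \cite{Pu2} and from \cite{dFEM} (see the proof of Theorem 1.2 in \cite{Zhu}). We apply it to the pull-back of $\mathcal M$ under the finite map onto $X$ from the Fermat hypersurface of degree $q$ in $\PP^{n+1}$. It follows that $(X,2N)$ is log canonical outside a closed set $\Sigma$ of dimension at most one.

An exceptional divisor whose center is not contained in $\Sigma$ has log discrepancy at least $2/2=1$ for $(X,N)$. So $(X,N)$ has a non-canonical center of dimension at most one. At a general point $x$ of this center the minimal log discrepancy of $(X,N)$ is less than two.

Let $V\in|\OO(2)|$ be a general member through $x$, and let $N'$ be the average of many further such members. The variety $V$ is klt: in a smooth local cover at $x$ it is smooth or has an ordinary double point. Put $D=(N+N')|_V\sim_\Q\OO(3)$. The pair $(X,V+N+N')$ is not log canonical at $x$. By inversion of adjunction \cite{Ka}, neither is $(V,D)$. By Bertini's theorem, $(V,2D)$ is log canonical outside a finite set.

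For small $\varepsilon>0$ the multiplier ideal $\mathcal J$ of $(V,(2-\varepsilon)D)$ therefore has finite colength. Since $K_V=\OO(1)$, Nadel vanishing gives $H^1(V,\mathcal J(8))=0$, and so
\[
\operatorname{length}(\OO_V/\mathcal J)\leq h^0(V,\OO(8))\leq\binom{n+9}{8}.
\]

Choose a divisor $E$ over $x\in V$ with $v_E(D)>a(E)$. Then $v_E(\mathcal J)>(2-\varepsilon)v_E(D)-a(E)>a(E)$ for small $\varepsilon$. So $(V,\mathcal J)$ is not log canonical at $x$. Let $\mathcal I\subset\OO_{X,x}$ be the preimage of $\mathcal J$. By adjunction $(X,V+\mathcal I)$ is not log canonical. As $\mathcal I$ contains the equation of $V$, its log canonical threshold is less than two.

The same holds for $\mathcal I\OO_U$, where $U\to X$ is the smooth local cover of degree at most two at $x$. In a regular local ring of dimension $n$, an ideal of finite colength and log canonical threshold $\tau$ has colength at least $n^n/(n!\,\tau^n)$ by \cite{dFEM}. The module $\OO_U$ is generated over $\OO_X$ by at most $n+1$ elements. Altogether we obtain
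\[
\frac{(n/2)^n}{n!}\leq(n+1)\binom{n+9}{8}.
\]
For $n=130$ the left side exceeds $e^{36}$ and the right side is less than $e^{34}$. For $n\geq130$, passing from $n$ to $n+1$ multiplies the left side by $\frac12(1+\frac1n)^n>1.3$ and the right side by $\frac{n+10}{n+1}<1.1$. The inequality is therefore false for all $n\geq130$.
\end{proof}

This completes the proof of Theorem \ref{thmCr}.

\begin{thebibliography}{BCHM}
\bibitem[Be]{Be} A. Beauville, \emph{$p$-elementary subgroups of the Cremona group}, J. Algebra \textbf{314} (2007).
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).
\bibitem[Bl]{Bl} J. Blanc, \emph{Finite abelian subgroups of the Cremona group of the plane}, C. R. Math. Acad. Sci. Paris \textbf{344} (2007).
\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013).
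\bibitem[BH]{BH} S. Brandhorst, T. Hofmann, \emph{Finite subgroups of automorphisms of K3 surfaces}, Forum Math. Sigma \textbf{11} (2023).
\bibitem[dFEM]{dFEM} T. de Fernex, L. Ein, M. Musta\c t\u a, \emph{Multiplicities and log canonical threshold}, J. Algebraic Geom. \textbf{13} (2004).
\bibitem[Fr]{Fr} K. Frantzen, \emph{Classification of K3-surfaces with involution and maximal symplectic symmetry}, Math. Ann. \textbf{350} (2011).
\bibitem[GHS]{GHS} T. Graber, J. Harris, J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003).
\bibitem[Ha]{Ha} O. Haution, \emph{Fixed point theorems involving numerical invariants}, Compos. Math. \textbf{155} (2019).
\bibitem[Ka]{Ka} M. Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. \textbf{167} (2007).
\bibitem[KL]{KL} J. Koll\'ar, M. Larsen, \emph{Quotients of Calabi--Yau varieties}, in: Algebra, Arithmetic, and Geometry, Vol. II, Progr. Math. \textbf{270}, Birkh\"auser, 2009.
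\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.
\bibitem[KZ]{KZ} J. Koll\'ar, Z. Zhuang, \emph{Essential dimension of isogenies}, arXiv:2402.15362.
\bibitem[LX]{LX} C. Li, C. Xu, \emph{Stability of valuations and Koll\'ar components}, J. Eur. Math. Soc. \textbf{22} (2020).
\bibitem[Lo1]{Lo4} K. Loginov, \emph{Actions of $(\Z/4)^4$ on rationally connected threefolds}, arXiv:2607.23587.
\bibitem[Lo2]{Lo3} K. Loginov, \emph{Finite abelian groups acting on rationally connected threefolds III: Classification}, arXiv:2611.28885.
\bibitem[LPZ]{LPZ} K. Loginov, A. Pinardin, Z. Zhang, \emph{Finite abelian groups acting on rationally connected threefolds II: groups of K3 type}, arXiv:2509.02531.
\bibitem[Mu]{Mu} S. Mukai, \emph{Finite groups of automorphisms of K3 surfaces and the Mathieu group}, Invent. Math. \textbf{94} (1988).
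\bibitem[Ni]{Ni} V. V. Nikulin, \emph{Finite automorphism groups of K\"ahler K3 surfaces}, Trans. Moscow Math. Soc. \textbf{38} (1980).
\bibitem[Og]{Og} K. Oguiso, \emph{A characterization of the Fermat quartic K3 surface by means of finite symmetries}, Compos. Math. \textbf{141} (2005).
\bibitem[Ol]{Ol} J. E. Olson, \emph{A combinatorial problem on finite abelian groups, I}, J. Number Theory \textbf{1} (1969).
\bibitem[Pr]{Pr} Yu. Prokhorov, \emph{Equivariant minimal model program}, Russian Math. Surveys \textbf{76} (2021).
\bibitem[Pu1]{Pu1} A. V. Pukhlikov, \emph{Birational automorphisms of a double space and double quadric}, Math. USSR-Izv. \textbf{32} (1989).
\bibitem[Pu2]{Pu2} A. V. Pukhlikov, \emph{Birationally rigid Fano hypersurfaces}, Izv. Math. \textbf{66} (2002).
\bibitem[SK]{SK} T. Shioda, T. Katsura, \emph{On Fermat varieties}, T\^ohoku Math. J. \textbf{31} (1979).
\bibitem[Xu]{Xu} C. Xu, \emph{Finiteness of algebraic fundamental groups}, Compos. Math. \textbf{150} (2014).
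\bibitem[Zha]{Zh} Q. Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. \textbf{590} (2006).
\bibitem[Zhu]{Zhu} Z. Zhuang, \emph{Birational superrigidity and K-stability of Fano complete intersections of index one}, Duke Math. J. \textbf{169} (2020).
\end{thebibliography}
\end{document}
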